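\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\am}{\mathrm{am}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}

\begin{document}

\title{Simplicial volume of Davis manifolds and separation types of walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 20F55, 20F65, 20J06}

\begin{abstract}
We determine which Davis manifolds have positive simplicial volume. Given a flag triangulation $L$ of a sphere, let $L^{\am}$ be the simplicial complex formed by the sets of vertices that generate amenable subgroups of the right-angled Coxeter group of $L$. The manifolds obtained from $L$ by the reflection group trick have positive simplicial volume if and only if the fundamental class of $L$ is nonzero in the real homology of $L^{\am}$. This solves a problem of Milizia in every dimension. The same argument finds all homology classes of zero $\ell^1$-seminorm in the commutator subgroup of any right-angled Coxeter group. It also shows that a manifold with a special cubulation has positive simplicial volume as soon as one vertex link passes the same test.
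\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
The $\ell^1$-seminorm $\|z\|$ of a real homology class $z$ is the infimum of $\sum|a_i|$ over the cycles $\sum a_i\sigma_i$ in that class. For the fundamental class of a closed oriented manifold $M$, it is the \emph{simplicial volume} $\|M\|$ \cite{Gro82}. In dimension at least two, negative curvature makes it positive \cite{Gro82}, and so does asphericity together with a hyperbolic fundamental group \cite{Min01}. A circle factor makes it vanish. When flats and negative curvature coexist, the available results are mostly sufficient conditions for one outcome or the other; see for instance \cite{CW20,CRW}. We give a necessary and sufficient condition for the manifolds produced by Davis's reflection group trick.

Let $L$ be a finite flag simplicial complex with vertex set $S$, let $W$ be its right-angled Coxeter group, and let $X$ be the Davis complex of $W$. If $L$ triangulates the sphere $S^{n-1}$, then $X$ is a contractible $n$-manifold \cite{Dav83}. A \emph{Davis manifold over $L$} is a quotient $M=\Gamma\backslash X$, where $\Gamma<W$ is torsion-free, has finite index and preserves orientation. The commutator subgroup of $W$ is one such $\Gamma$.

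Two distinct vertices of $L$ that are not adjacent form a \emph{missing edge}. We put
\[
L^{\am}:=\{T\subset S\;:\;\text{the missing edges contained in $T$ are pairwise disjoint}\}.
\]
This is a simplicial complex containing $L$. Its simplices are exactly the subsets of $S$ that generate amenable subgroups of $W$. All homology in this paper has real coefficients.

\begin{theorem}\label{thm:main}
Let $L$ be a flag triangulation of $S^{n-1}$ with $n\geq2$, and let $M$ be a Davis manifold over $L$. Then $\|M\|>0$ if and only if the fundamental class $[L]$ has nonzero image in $\tH_{n-1}(L^{\am})$.
\end{theorem}

\begin{rmk}
The condition is the unsolvability of one linear system, with an unknown for each $n$-simplex of $L^{\am}$. For fixed $n$, positivity of $\|M\|$ can therefore be decided in time polynomial in the number of vertices of $L$.
\end{rmk}

The condition can often be checked by hand. An \emph{empty square} is a $4$-cycle in $L$ whose two diagonals are missing edges.

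\begin{corollary}\label{cor:local}
In the setting of Theorem \ref{thm:main}, each of the following implies $\|M\|>0$.
\begin{enumerate}
\item Some vertex of $L$ lies on no empty square.
\item There is an $(n-1)$-simplex $\sigma=\{s_1,\dots,s_n\}$ of $L$ such that no pair $\{s_i,s_i'\}$ is a diagonal of an empty square. Here $s_i'$ is the vertex other than $s_i$ that completes $\sigma\setminus\{s_i\}$ to an $(n-1)$-simplex.
\end{enumerate}
\end{corollary}

Our argument applies to every flag complex and in every degree. Write $L_J$ for the full subcomplex of $L$ on $J\subset S$. There is a well-known isomorphism, recalled in Sections \ref{sec:hom} and \ref{sec:proofs},
\begin{equation}\label{eq:decomp}
H_k([W,W])\cong\bigoplus_{J\subset S}\tH_{k-1}(L_J).
\end{equation}

\begin{theorem}\label{thm:all}
Let $L$ be any finite flag complex and let $k\geq1$. A class $(z_J)_{J\subset S}$ in $H_k([W,W])$ has zero $\ell^1$-seminorm if and only if every $z_J$ maps to zero in $\tH_{k-1}((L_J)^{\am})$.
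\end{theorem}

The positive half of Theorem \ref{thm:main} is local, and it extends beyond reflection groups.

\begin{theorem}\label{thm:special}
Let $Y$ be a convex subcomplex of the Davis complex of a right-angled Coxeter group $W$. Suppose that $\Gamma<W$ acts freely on $Y$ and that $M=\Gamma\backslash Y$ is a closed oriented $n$-manifold, $n\geq2$. If some vertex of $Y$ has a link $\Lambda$ whose fundamental class is nonzero in $\tH_{n-1}(\Lambda^{\am})$, then $\|M\|>0$.
\end{theorem}

By Haglund and Wise \cite{HW08}, every closed manifold with a virtually special cubulation has a finite cover of this form. We do not claim a converse to Theorem \ref{thm:special}, and we do not treat Coxeter groups that are not right-angled.

\subsection{Connections with earlier work on Davis manifolds}
The characterization of Davis manifolds with positive simplicial volume was set as a goal by Milizia \cite{Mil24}. He solved the case $n=3$, and studied the case $n=4$ by means of simplicial maps between spheres and computer searches. Lai and Wan \cite{LW26} recently proved positivity for twelve-vertex flag $3$-spheres. As far as we know, no characterization was available for any $n\geq4$.

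Several sufficient conditions were known. If $L$ has no empty squares, then $W$ is hyperbolic and \cite{Min01} applies, but such spheres exist only for $n\leq4$ \cite{JS03}. Relative hyperbolicity gives further cases \cite{Fra18}. Gaifullin \cite{Gai13} proved that $M$ virtually dominates every closed oriented $n$-manifold when $L$ has a simplicial map of nonzero degree to the barycentric subdivision of the boundary of an $n$-simplex. This also forces $\|M\|>0$.

\subsection{Connections with isolated hypersurfaces}
Connell, Ruan and Wang \cite{CRW} proved that a closed nonpositively curved Riemannian manifold has positive simplicial volume if it contains an isolated, closed, totally geodesic hypersurface. Corollary \ref{cor:local}(1) is the counterpart of their theorem for the walls of $X$. It does not follow from their theorem, since a Davis manifold need not carry a Riemannian metric of nonpositive curvature \cite{DJL12}.

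Theorem \ref{thm:main} does not require any wall to be isolated. If $L$ is a pentagon, then $L^{\am}$ is a M\"obius band that collapses onto $L$. The operation $L\mapsto L^{\am}$ commutes with joins. So the join of two pentagons satisfies the criterion, although each of its vertices lies on an empty square.

\subsection{Comments on graph manifolds}
If $L$ is a suspension, then $L^{\am}$ is a cone. This reflects the fact that $M$ virtually splits off a circle. The criterion also detects vanishing when there is no such splitting.

For example, let $D_1$ be the join of $\{a,a'\}$ with a path from $b$ to $b'$. Let $D_2$ be the join of $\{b,b'\}$ with a path from $a$ to $a'$. Take both paths of length at least three, and glue the two discs along the square $aba'b'$. The result is a flag $2$-sphere $L$ whose Davis manifolds are graph manifolds. The complexes $D_1^{\am}$ and $D_2^{\am}$ are cones, and they meet in the simplex $\{a,a',b,b'\}$. Their union is a contractible subcomplex of $L^{\am}$ containing $L$, so $\|M\|=0$.

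\subsection{Outline of the proof and plan of the paper}
The proof adapts two ideas from \cite{CRW}.
\begin{enumerate}
\item[(A1)] A hypersurface that meets a simplex divides its vertices into two groups. This partition is the \emph{separation type} of the hypersurface. In \cite{CRW}, a simplex is cut into pieces according to separation types. All but boundedly many pieces lie along the legs of a tree, and the pieces are refilled inductively.
\item[(A2)] Following \cite{CW20}, the fundamental class is represented by a form with small support. In \cite{CRW}, the integral of this form over a simplex is bounded by an injectivity statement, without any Jacobian estimate.
\end{enumerate}
The hypersurfaces in \cite{CRW} are disjoint and isolated, and the legs are controlled by Mineyev's averaging \cite{Min01}. The walls of $X$ cross each other and may lie in product regions, so we need a different treatment of the legs.

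Fix a tuple $x=(x_0,\dots,x_k)$ of vertices of $X$. At each vertex $w$ we record the separation types of the walls adjacent to $w$, and call this finite piece of data the \emph{pattern} of $x$ at $w$. Roughly speaking, a pattern is \emph{thin} if it looks like a leg times something else, and \emph{thick} otherwise. Two facts drive the proof.
\begin{enumerate}
\item[(K1)] For a given tuple, each thick pattern occurs at no more than one vertex $w$ (Proposition \ref{prop:unique}).
\item[(K2)] Thin patterns can be filled inside $L^{\am}$, compatibly with their faces (Proposition \ref{prop:fill}).
\end{enumerate}
By (K2), a cocycle on $L^{\am}$ produces a function of patterns that vanishes on all thin ones. Summing this function over $w$ gives a group cocycle, which is bounded by (K1). No averaging is needed. Fact (K1) is related to the absence of long staircases in special cube complexes, which has been used to study median quasimorphisms \cite{BFL24}. The vanishing half of our theorems is a version of Gromov's amenability argument \cite{Gro82}; compare \cite{LS20}.

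Section \ref{sec:setting} fixes notation. We prove (K1) in Section \ref{sec:sep} and (K2) in Section \ref{sec:fill}. Section \ref{sec:hom} constructs the bounded cocycles and proves the vanishing statement. The results above are deduced in Section \ref{sec:proofs}.

\section{Setting and basic notations}\label{sec:setting}
Let $L$ be a finite flag complex with vertex set $S$. We identify simplices with their vertex sets, and count $\emptyset$ as a simplex. Put
\[
W=\langle\, S\mid s^2=1\text{ for }s\in S,\ \ st=ts\text{ for }\{s,t\}\in L\,\rangle .
\]
Word length is written $|\cdot|$, and $W_T$ is the subgroup generated by $T\subset S$. The \emph{components} of $T$ are the connected components of the graph whose vertex set is $T$ and whose edges are the missing edges contained in $T$.

Thus $T\in L^{\am}$ if and only if every component of $T$ has at most two elements. In that case $W_T\cong(\ZZ/2)^a\times D_\infty^b$ is amenable. Otherwise $W_T$ contains $\ZZ/2*\ZZ/2*\ZZ/2$ or $\ZZ/2*(\ZZ/2)^2$, and is not amenable.

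The Davis complex $X$ is the CAT(0) cube complex with vertex set $W$ and one cube for each coset $gW_\sigma$ with $\sigma\in L$. Its hyperplanes are called \emph{walls}. We use the following standard facts \cite{Dav08,Sag95}.
\begin{enumerate}
\item[(W1)] Each wall divides $W$ into two half-spaces. An edge $\{w,ws\}$ is dual to exactly one wall, and all edges dual to that wall have the same label $s$. The half-space containing $ws$ but not $w$ is
\[
h(w,s)=\{x\in W:|sw^{-1}x|<|w^{-1}x|\}.
\]
\item[(W2)] Two walls \emph{cross} if all four intersections of their half-spaces are nonempty. The labels of crossing walls are distinct and span an edge of $L$.
\item[(W3)] Any three elements of $W$ have a \emph{median}, that is, an element lying on a geodesic edge path between each two of them.
\item[(W4)] Each coset $gW_T$ has a shortest element $g_0$, and $|g_0u|=|g_0|+|u|$ for all $u\in W_T$.
\end{enumerate}

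Let $C_k(W)$ be the real vector space with basis $W^{k+1}$, equipped with the usual boundary, the $\ell^1$-norm and the diagonal left action of $W$. For $\Gamma<W$, the coinvariants $C_*(W)_\Gamma$ compute $H_*(\Gamma)$ together with its seminorm. One may replace the set $W$ here by any nonempty $\Gamma$-invariant subset. This seminorm agrees with the one on any $K(\Gamma,1)$ \cite{Gro82,Fri17}.

For $J\subset S$, let $\eps_J:W\to\{\pm1\}$ be the character equal to $-1$ on $J$ and to $1$ on $S\setminus J$. Put $\eps=\eps_S$. Let $C_*^J$ be the quotient of $C_*(W)$ by the relations $gx=\eps_J(g)x$, with the quotient norm. The dual of $C^J_k$ is the space of bounded functions $f:W^{k+1}\to\RR$ with $f(gx)=\eps_J(g)f(x)$. By the Hahn--Banach theorem, a class in $H_k(C^J_*)$ has positive seminorm if and only if some such bounded cocycle is nonzero on it.

\section{Separation types at a vertex}\label{sec:sep}

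\subsection{Patterns and their properties}
\begin{definition}[Patterns and separation types]
A \emph{$k$-pattern} is a tuple $P=(D_0,\dots,D_k)$ of simplices of $L$. Entries may be empty or repeated. The \emph{support} of $P$ is $V(P)=D_0\cup\dots\cup D_k$. The \emph{separation type} of $s\in V(P)$ is the nonempty set
\[
I(s)=\{j:s\in D_j\}.
\]
A component $U$ of $V(P)$ is \emph{linear} if $I$ takes at most two values on $U$, and \emph{branched} otherwise. The pattern $P$ is \emph{thin} if every entry $D_j$ meets a linear component, and \emph{thick} otherwise.
\end{definition}

For each $k$ there are finitely many $k$-patterns. A pattern with an empty entry is thick. Since each $D_j$ is a simplex,
\begin{equation}\label{eq:disjoint}
I(s)\cap I(t)=\emptyset\quad\text{whenever $\{s,t\}\subset V(P)$ is a missing edge.}
\end{equation}

For $x\in W$, put $D(x)=\{s\in S:|sx|<|x|\}$. By (W1), we have $s\in D(w^{-1}x)$ if and only if $x\in h(w,s)$.

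\begin{lemma}\label{lem:basic}
If $\{s,t\}$ is a missing edge, then $h(w,s)\cap h(w,t)=\emptyset$ for every $w\in W$. In particular, $D(x)$ is a simplex of $L$ for every $x\in W$.
\end{lemma}
\begin{proof}
The elements $w$, $ws$ and $wt$ lie in the three other intersections of half-spaces of these two walls. The walls do not cross, by (W2), so the fourth intersection is empty. The last claim follows because $L$ is flag.
\end{proof}

For $x=(x_0,\dots,x_k)\in W^{k+1}$, we write $D(x)=(D(x_0),\dots,D(x_k))$. We call $D(w^{-1}x)$ the \emph{pattern of $x$ at $w$}. In this pattern, $I(s)$ is the set of indices $j$ with $x_j\in h(w,s)$.

\begin{lemma}\label{lem:far}
Let $\sigma\in L$ and $g\notin W_\sigma$. If all entries of a tuple $x$ lie in $gW_\sigma$, then $D(x)$ is thin.
\end{lemma}
\begin{proof}
The shortest element $g_0$ of $gW_\sigma$ is nontrivial, so we can choose $s\in D(g_0)$. By (W4), $s\in D(x_j)$ for all $j$. By \eqref{eq:disjoint}, $s$ lies in no missing edge of the support. Hence $\{s\}$ is a linear component that meets every entry.
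\end{proof}

\subsection{Thick patterns occur at most once}
\begin{proposition}\label{prop:unique}
Let $x\in W^{k+1}$ and let $P$ be a thick $k$-pattern. Then there is at most one $w\in W$ with $D(w^{-1}x)=P$.
\end{proposition}
\begin{proof}
Suppose that $x$ has pattern $P=(D_0,\dots,D_k)$ at both $w$ and $w'$. For $s\in V(P)$, write $h_s=h(w,s)$ and $h'_s=h(w',s)$. Each of these half-spaces contains $x_j$ exactly when $j\in I(s)$.

\smallskip
\textbf{Step 1}: \emph{Let $\{s,t\}\subset V(P)$ be a missing edge with $h_s\neq h'_s$. Then $I(t)$ is the complement of $I(s)$ in $\{0,\dots,k\}$, and $h_t\neq h'_t$.}

Choose $i\in I(s)$ and $l\in I(t)$. Then $x_i$ lies in both $h_s$ and $h'_s$, while $x_l$ lies in neither, by \eqref{eq:disjoint}. Since $h_s\neq h'_s$, the two walls are distinct. They have the same label, so they do not cross. Hence one of the two half-spaces contains the other. The assertion is symmetric in $w$ and $w'$, so we may assume that $h'_s\subset h_s$.

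We have $w's\in h'_s\subset h_s$. The edge $\{w',w's\}$ is not dual to the wall of $h_s$, so $w'\in h_s$. The edge $\{w',w't\}$ has label $t\neq s$, so $w't\in h_s$ as well. Therefore
\[
w't\in h_s\cap h'_t,\qquad w'\in h_s\setminus h'_t,\qquad x_l\in h'_t\setminus h_s .
\]
The walls of $h_s$ and $h'_t$ do not cross, because $\{s,t\}$ is a missing edge. It follows that $h_s\cup h'_t=W$. Hence every index lies in $I(s)\cup I(t)$, and these two sets are disjoint by \eqref{eq:disjoint}. Finally, $h'_t$ meets $h_s$, whereas $h_t$ does not, by Lemma \ref{lem:basic}. So $h_t\neq h'_t$.

\smallskip
\textbf{Step 2}: \emph{If $s$ lies in a branched component, then $h_s=h'_s$.}

Suppose that $h_s\neq h'_s$. Apply Step 1 repeatedly along paths of missing edges starting at $s$. Every element of the component of $s$ then has separation type $I(s)$ or its complement. So the component is linear.

\smallskip
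\textbf{Step 3}: \emph{We have $w=w'$.}

Since $P$ is thick, some entry $D_j$ meets no linear component. By Step 2, $h_s=h'_s$ for every $s\in D_j$. Let $m$ be a median of $x_j$, $w$ and $w'$. Suppose that $w\neq m$, and let $ws$ be the next vertex on a geodesic from $w$ to $m$. Then $ws$ is closer than $w$ to both $x_j$ and $w'$, so $h(w,s)$ contains both. As it contains $x_j$, we have $s\in D_j$. Hence $w'\in h(w,s)=h(w',s)$, which is impossible. So $w=m$, and by symmetry $w'=m$.
\end{proof}

\section{Filling thin patterns}\label{sec:fill}
Let $U$ be a linear component of a pattern $P$, with $|U|\geq2$. By \eqref{eq:disjoint} and connectedness, exactly two separation types occur on $U$, and they are disjoint. They divide $U$ into two nonempty sets $U'$ and $U''$. Each of these is contained in an entry of $P$, so it is a simplex of $L$. Moreover,
\begin{equation}\label{eq:trace}
D_j\cap U\in\{\emptyset,U',U''\}\quad\text{for every }j.
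\end{equation}
The pair $\{U',U''\}$ is the unique bipartition of the connected graph of missing edges on $U$. In particular, it depends only on $U$ and not on $P$.

For each set $U$ that arises in this way, fix once and for all a missing edge $e_U\subset U$. It has one endpoint in $U'$ and one in $U''$. Let $K_U\subset L^{\am}$ be the union of the closed simplices $U'$, $U''$ and $e_U$. This is two disjoint simplices joined by an edge, so it is contractible. If $|U|=1$, let $K_U$ be the vertex $U$.

\begin{definition}[Carrier]
The \emph{carrier} $K(P)$ of a pattern $P$ consists of all $T\in L^{\am}$ such that $T\subset V(P)$ and $T\cap U\in K_U$ for every linear component $U$ of $V(P)$.
\end{definition}

\begin{lemma}\label{lem:carrier}
Let $P$ be a thin pattern, and let $P'$ be obtained from $P$ by deleting some but not all entries. Then:
\begin{enumerate}
\item $K(P)$ is contractible;
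\item $P'$ is thin;
\item $K(P')\subset K(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) No missing edge joins different components of $V(P)$. Hence $K(P)$ is the join of the complexes $K_U$, for $U$ linear, and $(L_U)^{\am}$, for $U$ branched. At least one component is linear, so the join has a contractible factor.

For (2) and (3), let $U$ be a linear component of $V(P)$. By \eqref{eq:trace}, one of the following holds.
\begin{itemize}
\item[(a)] $U\subset V(P')$. Then $U$ is a component of $V(P')$. It is linear for $P'$, because deleting entries cannot increase the number of separation types on $U$.
\item[(b)] $U\cap V(P')$ is $\emptyset$, $U'$ or $U''$. Then every element of $U\cap V(P')$ is a one-point component of $V(P')$, and such a component is linear.
\end{itemize}
In both cases, every element of $U\cap V(P')$ lies in a linear component for $P'$. Each entry of $P'$ meets some such $U$, which proves (2).

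Now let $T\in K(P')$. In case (a), $T\cap U\in K_U$ by the definition of $K(P')$. In case (b), $T\cap U$ is a possibly empty face of $U'$ or $U''$, so again $T\cap U\in K_U$. This proves (3).
\end{proof}

Let $\cP_k$ be the real vector space with basis the $k$-patterns. The alternating sum of deletions of one entry makes $\cP_*$ a chain complex, and $D:C_*(W)\to\cP_*$ is a chain map. By Lemma \ref{lem:carrier}(2), the thin patterns span a subcomplex $\cP_*^{\thin}$. Write $C_*(L^{\am})$ for the complex of oriented simplicial chains.

\begin{proposition}\label{prop:fill}
There is a chain map $\phi:\cP^{\thin}_*\to C_*(L^{\am})$ that sends each thin $0$-pattern to a vertex and each thin pattern $P$ to a chain in $K(P)$.
\end{proposition}
\begin{proof}
Send a thin $0$-pattern $(D_0)$ to any vertex of $D_0$. Let $P$ be a thin $k$-pattern with $k\geq1$, and suppose that $\phi$ is defined in lower degrees. By Lemma \ref{lem:carrier}(3), $\phi(\del P)$ is a reduced cycle in $K(P)$. By Lemma \ref{lem:carrier}(1), it bounds a chain in $K(P)$. Take this chain as $\phi(P)$.
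\end{proof}

\section{Homological arguments}\label{sec:hom}

\subsection{Notations and goals}\label{subsec:cubes}
Let $\sigma=[s_1,\dots,s_k]$ be an oriented simplex of $L$. Write $\sigma_i$ for the face that omits $s_i$, so that $\del\sigma=\sum_i(-1)^{i-1}\sigma_i$. We use augmented chains on $L$ and $L^{\am}$, so the boundary of a vertex is $\emptyset$.

The cube of $X$ on $W_\sigma$, oriented by the order $s_1,\dots,s_k$, is denoted by $Q(\sigma)$. It satisfies $sQ(\sigma)=-Q(\sigma)$ for $s\in\sigma$, and
\[
\del Q(\sigma)=\sum_{i=1}^k(-1)^{i-1}(s_i-1)Q(\sigma_i).
\]
The standard triangulation of this cube is the chain
\[
\square(\sigma)=\sum_{\pi}\operatorname{sgn}(\pi)\,(1,\ s_{\pi(1)},\ s_{\pi(1)}s_{\pi(2)},\ \dots,\ s_1\cdots s_k)\in C_k(W),
\]
where $\pi$ runs over the permutations of $\{1,\dots,k\}$. It satisfies the same boundary formula as $Q(\sigma)$. Put
\[
Z(\sigma)=\Big(\prod_{i=1}^k\frac{1-s_i}{2}\Big)\square(\sigma),\qquad Z(\emptyset)=(1).
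\]
Then $gZ(\sigma)=\eps(g)Z(\sigma)$ for $g\in W_\sigma$. Since $(s-1)(1-s)/2=s-1$, we also have
\begin{equation}\label{eq:dZ}
\del Z(\sigma)=O(\sigma)-Z(\del\sigma),\qquad\text{where}\quad O(\sigma):=\sum_{i=1}^k(-1)^{i-1}s_iZ(\sigma_i).
\end{equation}
The chain $O(\sigma)$ is the part of the boundary of the cube that lies opposite the vertex $1$. We extend $Q$, $Z$ and $O$ linearly to chains of $L$.

It follows that $gQ(\sigma)\mapsto gZ(\sigma)$ is a well-defined, equivariant, augmentation-preserving chain map $C_*(X)\to C_*(W)$. The complex $X$ is contractible and has finite cell stabilizers. So both complexes are projective resolutions of $\RR$ over $\RR[W]$, and this map is an equivariant chain homotopy equivalence.

Now impose the relations $gx=\eps_J(g)x$ on $C_*(X)$. The cube $Q(\sigma)$ survives exactly when $\sigma\subset J$, and its boundary becomes $-2Q(\del\sigma)$. Hence
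\[
\iota_J(\sigma):=(-\tfrac12)^{|\sigma|}Z(\sigma)\in C^J_{|\sigma|},\qquad\sigma\in L_J,
\]
commutes with the boundary maps and induces isomorphisms
\begin{equation}\label{eq:iota}
\iota_J:\tH_{k-1}(L_J)\xrightarrow{\ \cong\ }H_k(C_*^J).
\end{equation}
Write $\iota=\iota_S$. This section is devoted to the following statement.

\begin{proposition}\label{prop:twisted}
Let $k\geq1$ and $z\in\tH_{k-1}(L)$. Then $\|\iota(z)\|=0$ if and only if $z$ maps to zero in $\tH_{k-1}(L^{\am})$.
\end{proposition}

\subsection{Construction of bounded cocycles}
Fix $k\geq1$ and a simplicial $(k-1)$-cocycle $\alpha$ on $L^{\am}$. Define a linear functional $A$ on $\cP_{k-1}$ by
\[
A(P)=\begin{cases}\alpha(\phi(P))&\text{if $P$ is thin},\\ 0&\text{if $P$ is thick}.\end{cases}
\]
Put $F_\alpha=A\circ\del$, which is a functional on $\cP_k$.

\begin{lemma}\label{lem:F}
The functional $F_\alpha$ has the following properties.
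\begin{enumerate}
\item $F_\alpha\circ\del=0$, and $F_\alpha$ vanishes on every thin pattern.
\item $F_\alpha(D(gZ(\sigma)))=0$ whenever $\sigma\in L$, $|\sigma|=k$ and $g\notin W_\sigma$.
\item $F_\alpha(D(Z(z)))=\alpha(z)$ for every reduced $(k-1)$-cycle $z$ of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion follows from $\del\circ\del=0$. If $P$ is thin, then so are its faces, and
\[
F_\alpha(P)=\alpha(\phi(\del P))=\alpha(\del\phi(P))=0.
\]

(2) This follows from (1) and Lemma \ref{lem:far}.

(3) Applying $\del$ to \eqref{eq:dZ} gives $\del O(\sigma)=O(\del\sigma)$ for $|\sigma|\geq2$. For a vertex $s$, we have $O([s])=(s)$.

Every tuple in $O(\sigma)$ has its entries in $W_\sigma\setminus\{1\}$. The entries of its pattern are therefore nonempty subsets of $\sigma$. All components of the support are single points, so the pattern is thin, and its carrier is a face of $\sigma$. Hence $\phi(D(O(\sigma)))$ is defined, and it is a chain of dimension $|\sigma|-1$ in the closed simplex $\sigma$. It thus equals $\lambda_\sigma\sigma$ for some number $\lambda_\sigma$. For a vertex, $\lambda_\sigma=1$. Taking boundaries and using induction gives $\lambda_\sigma=1$ for all nonempty $\sigma$.

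If $\del z=0$, then $\del Z(z)=O(z)$ by \eqref{eq:dZ}. Therefore
\[
F_\alpha(D(Z(z)))=A(D(O(z)))=\alpha(\phi(D(O(z))))=\alpha(z).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:cocycle}
The formula
\[
c_\alpha(x)=\sum_{w\in W}\eps(w)\,F_\alpha(D(w^{-1}x)),\qquad x\in W^{k+1},
\]
defines a bounded cocycle with $c_\alpha(gx)=\eps(g)c_\alpha(x)$. For every reduced $(k-1)$-cycle $z$ of $L$, it satisfies $c_\alpha(\iota(z))=(-1)^k\alpha(z)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:F}(1), only thick patterns contribute to the sum. By Proposition \ref{prop:unique}, each of them occurs for at most one $w$. So the sum is finite, and
\begin{equation}\label{eq:bound}
\sum_{w\in W}|F_\alpha(D(w^{-1}x))|\leq\sum_{P}|F_\alpha(P)|,
\end{equation}
where $P$ runs over the finitely many $k$-patterns. The right side does not depend on $x$.

Equivariance follows by replacing $w$ with $gw$. Each summand is a cocycle in $x$ by Lemma \ref{lem:F}(1), so $c_\alpha$ is a cocycle.

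Let $|\sigma|=k$. By Lemma \ref{lem:F}(2), only the $2^k$ elements $w\in W_\sigma$ contribute to $c_\alpha(Z(\sigma))$. For these, $w^{-1}Z(\sigma)=\eps(w)Z(\sigma)$. Hence $c_\alpha(Z(\sigma))=2^kF_\alpha(D(Z(\sigma)))$. Lemma \ref{lem:F}(3) now gives $c_\alpha(Z(z))=2^k\alpha(z)$, which is the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{prop:twisted}}
\begin{proof}
We use the same letter $z$ for a cycle representing the class. Suppose first that $z$ is not a boundary in $L^{\am}$. Then there is a cocycle $\alpha$ on $L^{\am}$ with $\alpha(z)\neq0$. By Proposition \ref{prop:cocycle}, the bounded cocycle $c_\alpha$ is nonzero on $\iota(z)$. So $\|\iota(z)\|>0$.

Suppose now that $z=\del y$ for a chain $y$ of $L^{\am}$. For $T\subset S$ and $j\geq0$, let $B^j(T)$ be the space of bounded functions $f:W_T^{j+1}\to\RR$ with $f(gx)=\eps(g)f(x)$ for all $g\in W_T$.

If $T$ is a nonempty simplex of $L^{\am}$, then the complex $B^*(T)$ is exact in every degree $j\geq0$. Indeed, let $\mu$ be a left-invariant mean on the amenable group $W_T$. Then
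\[
(hf)(x_1,\dots,x_j)=\mu\big(g\mapsto f(g,x_1,\dots,x_j)\big)
\]
is a contracting homotopy. In degree zero we have $hf=f(1)\mu(\eps)=0$, because left translation by an element of $T$ changes the sign of $\eps$.

The restriction map $B^j(S)\to B^j(T)$ is onto. To see this, extend a function equivariantly to the tuples that lie in a single left coset of $W_T$, and by zero to all other tuples. Let $E_j(T)$ be the space of linear functionals on $B^j(S)$ that factor through this restriction. The complexes $E_*(T)$ increase with $T$, and $E_*(T)$ is the algebraic dual of $B^*(T)$. In particular, $E_*(T)$ is exact for every nonempty $T\in L^{\am}$.

For $\sigma\in L$, evaluation on $\iota(\sigma)$ is an element of $E_{|\sigma|}(\sigma)$. We extend this assignment to a map $\widehat\iota$ on the oriented simplices of $L^{\am}$ that commutes with the boundary maps and satisfies $\widehat\iota(T)\in E_{|T|}(T)$. This is done by induction on $|T|$. If $T\notin L$, then $\widehat\iota(\del T)$ is a cycle in the exact complex $E_*(T)$, and we let $\widehat\iota(T)$ be an element of $E_{|T|}(T)$ that it bounds.

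For every cocycle $f\in B^k(S)$, we obtain
\[
f(\iota(z))=\widehat\iota(\del y)(f)=\widehat\iota(y)(\delta f)=0.
\]
By the Hahn--Banach theorem, $\|\iota(z)\|=0$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Write $[L]=\sum_\sigma z_\sigma\sigma$, the sum being over the $(n-1)$-simplices of $L$. The fundamental class of $X$ is the locally finite cycle
\[
\sum_\sigma z_\sigma\sum_{g\in W/W_\sigma}\eps(g)\,gQ(\sigma).
\]
In particular, $\eps$ is the orientation character, so $\Gamma\subset\ker\eps$. Put $d=[W:\Gamma]$.

The quotient map $p:C_*(W)_\Gamma\to C_*^S$ has norm at most $1$. The group $\Gamma$ acts freely on cubes, so $M$ has $d/2^n$ cubes of each type $\sigma$. Hence
\[
p[M]=d\,2^{-n}Z([L])=\pm d\,\iota[L].
\]
The transfer $\tau:C_*^S\to C_*(W)_\Gamma$, given by $\tau(x)=\sum_{g\in\Gamma\backslash W}\eps(g)gx$, has norm at most $d$ and satisfies $p\circ\tau=d$. The space $H_n(\Gamma)$ is spanned by $[M]$, and $\iota[L]\neq0$ by \eqref{eq:iota}. It follows that $\tau(\iota[L])=\pm[M]$. The two norm bounds give
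\[
\|M\|=d\,\|\iota[L]\|.
\]
Proposition \ref{prop:twisted} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all} and Theorem \ref{thm:special}}
\begin{proof}[Proof of Theorem \ref{thm:all}]
The characters of $W/[W,W]=(\ZZ/2)^S$ are the $\eps_J$. By Fourier inversion on this finite group, the natural map
\[
C_*(W)_{[W,W]}\longrightarrow\bigoplus_{J\subset S}C_*^J
\]
is a bounded isomorphism of complexes with bounded inverse. Together with \eqref{eq:iota}, it gives \eqref{eq:decomp}. It also shows that $(z_J)$ has zero seminorm if and only if $\|\iota_J(z_J)\|=0$ for every $J$.

Fix $J$. The group $W_J$ is the right-angled Coxeter group of $L_J$. Let $r:W\to W_J$ be the retraction that kills $S\setminus J$. Then $\eps_J=\eps\circ r$. So the inclusion $W_J\to W$ and the retraction $r$ induce chain maps of norm at most $1$ between $C_*^J$ and the corresponding complex for $W_J$. Their composite on the latter complex is the identity. Hence the seminorm of $\iota_J(z_J)$ can be computed in $W_J$. Now apply Proposition \ref{prop:twisted} to $L_J$.
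\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
After translating $Y$ and conjugating $\Gamma$, we may assume that the given vertex is $1$. Let $Y^0$ be the vertex set of $Y$, and put $J=S\cap Y^0$. By convexity, $\Lambda=L_J$, and $D(y)\subset J$ for every $y\in Y^0$. The cubes at $1$ in the fundamental cycle of $Y$ form a chain $Q(z)$, where $z$ is the fundamental cycle of $\Lambda$.

Choose an $(n-1)$-cocycle $\alpha$ on $\Lambda^{\am}$ with $\alpha(z)\neq0$, and construct $F_\alpha$ using $\Lambda$ in place of $L$. A pattern with entries in $\Lambda$ is thin for $\Lambda$ if and only if it is thin for $L$. For $x\in(Y^0)^{n+1}$, put
\[
c(x)=\sum_{\gamma\in\Gamma}F_\alpha(D(\gamma^{-1}x)).
\]
Exactly as in \eqref{eq:bound}, Proposition \ref{prop:unique} shows that the sum is finite and uniformly bounded. So $c$ is a bounded $\Gamma$-invariant cocycle.

The space $Y$ is contractible. By Subsection \ref{subsec:cubes}, $[M]$ is therefore represented by the sum of the chains $gZ(\sigma)$, where $gQ(\sigma)$ runs over one positively oriented $n$-cube from each $\Gamma$-orbit. Consequently, $c([M])$ is the sum of $F_\alpha(D(gZ(\sigma)))$ over all positively oriented $n$-cubes $gQ(\sigma)$ of $Y$. The cubes that do not contain $1$ contribute zero, by Lemma \ref{lem:far} and Lemma \ref{lem:F}(1). The others contribute $F_\alpha(D(Z(z)))=\alpha(z)$, by Lemma \ref{lem:F}(3). So $c([M])\neq0$, and $\|M\|>0$.
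\end{proof}

\subsection{Proof of Corollary \ref{cor:local}}
\begin{proof}
By Theorem \ref{thm:main}, it suffices to show in each case that $[L]$ is nonzero in $\tH_{n-1}(L^{\am})$.

(1) Suppose that $v$ lies on no empty square. Let $N$ be the set of neighbors of $v$, so that $L_N$ is the link of $v$. For $u\notin N\cup\{v\}$, the common neighbors of $u$ and $v$ form a possibly empty simplex $N_u$. Otherwise two of them would form an empty square with $u$ and $v$.

Let $K_1$ be the closed star of $v$ in $L^{\am}$. Let $K_2$ consist of the simplices $T\in L^{\am}$ with $v\notin T$ and $T\cap N\in L$. We claim that $K_1\cup K_2=L^{\am}$. Indeed, suppose that $T\in L^{\am}$ does not contain $v$ but contains a missing edge $\{s,t\}\subset N$. Every other vertex of $T$ is adjacent to both $s$ and $t$. Since the sets $N_u$ are simplices, it follows that $T\subset N$. Hence $T\in K_1$.

The intersection $K_1\cap K_2$ is the union of $L_N$ with the simplices $N_u\cup\{u\}$. Each of these simplices either collapses onto $N_u$ or is an isolated point. So the fundamental class $[L_N]$ is nonzero in $\tH_{n-2}(K_1\cap K_2)$. The simplices of $L$ that contain $v$ lie in $K_1$, and the others lie in $K_2$. Therefore the Mayer--Vietoris boundary map sends $[L]$ to $\pm[L_N]\neq0$.

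(2) Since $L$ is flag of dimension $n-1$, each $\{s_i,s_i'\}$ is a missing edge. By hypothesis, the common neighbors of $s_i$ and $s_i'$ form a simplex. Adding $s_i$ to this simplex gives a simplex containing $\sigma$, so these common neighbors are exactly the elements of $\sigma\setminus\{s_i\}$.

If $\sigma\cup\{u\}$ is an $n$-simplex of $L^{\am}$, then $u$ is adjacent to all but one vertex of $\sigma$. Hence the $n$-simplices of $L^{\am}$ containing $\sigma$ are the simplices $T_i=\sigma\cup\{s_i'\}$. Choose $u_i\in\sigma\setminus\{s_i\}$, and put $\rho_i=T_i\setminus\{u_i\}$. A vertex that can be added to $\rho_i$ in $L^{\am}$ must be adjacent to both $s_i$ and $s_i'$, so it equals $u_i$. Thus $T_i$ is the only $n$-simplex containing $\rho_i$.

Write $\sigma^*$ and $\rho_i^*$ for the dual basis cochains. For a suitable choice of signs, $\alpha=\sigma^*+\sum_i\pm\rho_i^*$ is a cocycle on $L^{\am}$. No $\rho_i$ is a simplex of $L$, so $\alpha([L])=\pm1$.
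\end{proof}

\end{document}
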